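\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathcal U}
\newcommand{\Bpq}{\mathsf B_{p,q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\n}{\bar n}
\DeclareMathOperator*{\Lim}{Lim}

\begin{document}

\title{Coarse Lipschitz geometry of Besov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle two questions on the nonlinear geometry of the spaces
$\ell_p(\ell_q)$ and $(\sum_n\ell_q^n)_{\ell_p}$, which are the Besov
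spaces on $\R^d$ and on the torus. First, for $1\le p,q,r<\infty$, the
space $\ell_r$ coarse Lipschitz embeds into $\ell_p(\ell_q)$ only if
$r=p$ or $r=q$. In particular, $L_p$ is not uniformly homeomorphic to
$\ell_p(\ell_2)$ for $1\le p<2$. The proof is a differentiation argument
on an infinite-dimensional torus. Second, for all $1<p,q<\infty$, every
Banach space that is coarsely equivalent or uniformly homeomorphic to
$(\sum_n\ell_q^n)_{\ell_p}$ is linearly isomorphic to it. This removes
the restriction on the exponents from a theorem of Kalton \cite{Kal13}.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ribe's theorem \cite{Rib76} says that uniformly homeomorphic Banach
spaces have the same finite-dimensional subspaces, up to a constant.
How much of the infinite-dimensional structure is preserved has been
studied in two ways. One can ask which spaces embed nonlinearly into a
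given space, or which spaces are nonlinearly equivalent to it. We refer
to \cite{BL00,GLZ14,BL25} for accounts of both directions.

We consider these questions for the spaces
\[
 \ell_p(\ell_q)\qquad\text{and}\qquad
 \Bpq:=\Big(\sum_{n=1}^\infty\ell_q^n\Big)_{\ell_p}.
\]
By means of wavelets, they are isomorphic to the Besov spaces
$B^s_{q,p}(\R^d)$ and $B^s_{q,p}(\T^d)$, respectively \cite{Tri08}.
Let us review what is known.

Regarding embeddings, Kalton and Randrianarivony \cite{KR08} proved that
$\ell_r$ coarse Lipschitz embeds into $\ell_p\oplus\ell_q$ only if
$r\in\{p,q\}$. Their two tools are approximate midpoints and
concentration on Hamming graphs. For the target $\ell_p(\ell_q)$, with
$1<p,q<\infty$, the first tool excludes $r>\max\{p,q\}$ and the second
excludes $r<\min\{p,q\}$. For $r$ between $p$ and $q$ they apply one tool
to each summand of $\ell_p\oplus\ell_q$, and $\ell_p(\ell_q)$ has no such
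splitting. Ribe's theorem does not decide the matter either, because
$\ell_r$ is finitely representable in $\ell_p(\ell_q)$ whenever $p<r<q$
and whenever $\min\{p,q\}<r\le2$, see \cite{Ray85}. As far as we know, the
question was open even for Hilbert space, when $p$ and $q$ lie on opposite
sides of $2$.

Regarding equivalences, Johnson, Lindenstrauss and Schechtman
\cite{JLS96} proved that $\ell_p$, $1<p<\infty$, is determined by its
uniform structure. This covers $\Bpq$ for $q\in\{2,p\}$, since then
$\Bpq$ is isomorphic to $\ell_p$. Kalton \cite{Kal13} proved that $\Bpq$,
$1<p,q<\infty$, is determined by its uniform structure provided that
$p<\min\{q,2\}$ or $p>\max\{q,2\}$. This leaves the exponents $p$ between
$2$ and $q$, including all the $\ell_2$-sums $\mathsf B_{2,q}$ with
$q\ne2$.

We answer both questions. We do not decide whether $\ell_p(\ell_q)$ itself
is determined by its uniform structure. All Banach spaces below are real.

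\begin{definition}[Coarse Lipschitz embedding]
A map $F\colon Y\to X$ between Banach spaces is a \emph{coarse Lipschitz
embedding} if there are $A,B\ge1$ such that
\begin{equation}\label{e:CL}
 A^{-1}\|x-y\|-B\le\|F(x)-F(y)\|\le A\|x-y\|+B,\qquad x,y\in Y.
\end{equation}
If, in addition, $\sup_{x\in X}\operatorname{dist}(x,F(Y))<\infty$, then
$X$ and $Y$ are \emph{coarsely equivalent}.
\end{definition}

Uniformly homeomorphic Banach spaces are coarsely equivalent. Our first
result is the following.

\begin{theorem}\label{t:embed}
Let $1\le p,q,r<\infty$. Then $\ell_r$ coarse Lipschitz embeds into
$\ell_p(\ell_q)$ if and only if $r\in\{p,q\}$.
\end{theorem}

The proof uses long blocks of unit vectors whose coefficients follow a
cosine wave. Changing the phase of the wave is almost the same as
shifting the support of the block, and a weak limit does not see such a
shift. With infinitely many blocks we obtain a map on the group $\T^\N$
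that is triangular with respect to a chain of band projections. We
differentiate it along the coordinate circles and average over Haar
measure. Shifts of supports are familiar from the interlacing graphs of
Kalton \cite{Kal07}. Differentiating along an increasing sequence of
finite-dimensional subspaces, with the help of a product measure, goes
back to the infinite-dimensional Rademacher theorem, see \cite{Aro76} and
\cite[Chapter~6]{BL00}.

Our second result covers all reflexive Besov spaces on the torus.

\begin{theorem}\label{t:rigid}
Let $1<p,q<\infty$. If a Banach space is coarsely equivalent to $\Bpq$,
in particular if it is uniformly homeomorphic to $\Bpq$, then it is
linearly isomorphic to $\Bpq$.
\end{theorem}

For $p\ne2$ the new ingredient is a mixed-norm version of the theorem of
Johnson and Odell \cite{JO74} on complemented subspaces of $L_p$.

\begin{proposition}\label{p:JO}
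Let $1<p,q<\infty$ with $p\notin\{2,q\}$. A complemented subspace of
$L_p(L_q)$ that contains neither $\ell_2$ nor $\ell_q$ is isomorphic to a
complemented subspace of $\Bpq$.
\end{proposition}

For $p=2$ we use instead a quantitative estimate and a change of density.

In Section~\ref{s:torus} we construct the map on $\T^\N$, and in
Section~\ref{s:diff} we differentiate it and prove Theorem~\ref{t:embed}.
Section~\ref{s:linear} contains the linear theory, including
Proposition~\ref{p:JO}. In Section~\ref{s:rigid} we prove
Theorem~\ref{t:rigid}, and in Section~\ref{s:ex} we give examples. Two
estimates that follow from known arguments are proved in
Appendix~\ref{s:app}.

\section{An infinite-dimensional torus}\label{s:torus}

In this section and the next, $1\le p,q,r<\infty$ and $X=\ell_p(\ell_q)$.
The aim of this section is Proposition~\ref{p:torus}.

\subsection{Notation}
For $x=(x_\kappa)_\kappa\in X$, where $x_\kappa\in\ell_q$, set
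$N(x):=(\|x_\kappa\|_q)_\kappa\in\ell_p$. Then $N$ is subadditive and
$\|N(x)\|=\|x\|$. If $y_1,\dots,y_n\in X$ are disjoint, then
\begin{equation}\label{e:disjoint}
 N\Big(\sum y_l\Big)=\Big(\sum N(y_l)^q\Big)^{1/q},\qquad
 \Big\|\sum y_l\Big\|^\theta\ge\sum\|y_l\|^\theta,
 \quad\theta:=\max\{p,q\}.
\end{equation}

Fix a free ultrafilter $\U$ on $\N$. A limit over increasing tuples
$\n=(n_1,\dots,n_k)$ always means $\lim_{n_1,\U}\cdots\lim_{n_k,\U}$. For
bounded families in $X$ or in $\ell_p$, we write $\Lim$ for the
coordinatewise limit. By Fatou's lemma, $\|\Lim y\|\le\lim\|y\|$.

Let $G$ be a bounded $X$-valued function of increasing $k$-tuples. For
$0\le l\le k$, let $G_l(n_1,\dots,n_l)$ be its coordinatewise limit over
the last $k-l$ variables. We call $h_l:=G_l-G_{l-1}$ the
\emph{differences} of $G$. If $(b_n)$ is bounded and coordinatewise null
in $\ell_q$, then $\lim\|a+b_n\|_q^q=\|a\|_q^q+\lim\|b_n\|_q^q$. Using
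this $k$ times in each coordinate $\kappa$, we get
\begin{equation}\label{e:pyth}
 \big(\Lim N(G)\big)^q=N(G_0)^q+\sum_{l=1}^k\big(\Lim N(h_l)\big)^q .
\end{equation}

Finally, $\T=\R/\mathbb Z$, and $|t|$ is the distance from $t\in\T$ to $0$.

\subsection{Rotating one block}
For each $d\in\N$ fix a multiple $k=k(d)$ of $d^2$. If $r<q$, take it so
large that
\begin{equation}\label{e:k}
 d^2k^{1/q-1/r}\le1/d .
\end{equation}
Let $g(t):=\cos2\pi t$. For $t\in\T$ and an increasing $k$-tuple $\n$, set
\[
 u(t;\n):=k^{-1/r}\sum_{l=1}^kg(t+l/d)\,e_{n_l}\in\ell_r .
\]
Then $\|u(t;\n)\|\le1$ and $\|u(t;\n)-u(t';\n)\|\le2\pi|t-t'|$. As
$d\to\infty$, the last norm converges to $\lambda(t-t')$, where
\[
 \lambda(t):=\|g(\cdot+t)-g\|_{L_r(\T)}=c_r|\sin\pi t|,\qquad c_r>0.
\]

\begin{lemma}\label{l:block}
Let $H\colon\ell_r\to X$ satisfy $\|H(x)-H(y)\|\le\|x-y\|+1/k$. Set
\[
 w(t):=\Lim_{\n}H(u(t;\n)),\qquad
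 c(t):=\Lim_{\n}N\big(H(u(t;\n))-w(t)\big).
\]
There is an absolute constant $C$ such that, for all $t,t'\in\T$,
\begin{enumerate}[(a)]
\item $\|w(t)-w(t')\|\le Cd^{-1/r}$;
\item if $r<q$, then $\|c(t)\|\le Cd^{-1/r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $0\le s<k$. Given an increasing $(k+s)$-tuple, let $\n'$ consist of
its first $k$ entries and $\n''$ of its last $k$ entries. The vectors
$u(t;\n')$ and $u(t+s/d;\n'')$ have the same coefficient at $e_{n_l}$ for
$s<l\le k$. Hence
\begin{equation}\label{e:shift}
 \|H(u(t;\n'))-H(u(t+s/d;\n''))\|\le(2s/k)^{1/r}+1/k .
\end{equation}
Taking limits, we get the same bound for $\|w(t)-w(t+s/d)\|$. Choose
$0\le s<d$ with $|t+s/d-t'|\le1/d$. Then
$\|w(t)-w(t')\|\le(2d/k)^{1/r}+2\pi/d+2/k$, which proves (a).

For (b), let $G(\n):=H(u(t;\n))$, with differences $h_l$. Changing one
entry of $\n$ changes $G$ by at most $3k^{-1/r}$, so
$\|h_l\|\le3k^{-1/r}$. Put $b_l:=\Lim N(h_l)\in\ell_p$ for $1\le l\le k$,
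and $b_l:=0$ for all other integers $l$. For such sequences we use the
norm $\|b\|_*:=\|(\sum_l|b_l|^q)^{1/q}\|_{\ell_p}$. By \eqref{e:pyth}
applied to $G-G_0$, we have $\|c(t)\|=\|b\|_*$.

Let $s$ be a multiple of $d$, so that $t+s/d=t$ in $\T$. The $l$-th
difference of the function $G(\n')-G(\n'')$ is
$h_l(n_1,\dots,n_l)-h_{l-s}(n_{s+1},\dots,n_l)$, where terms with an index
outside $[1,k]$ are zero. The limit of its image under $N$ is at least
$|b_l-b_{l-s}|$. Thus \eqref{e:pyth} and \eqref{e:shift} give
\[
 \|(b_l-b_{l-s})_l\|_*\le(2s/k)^{1/r}+1/k .
\]
Let $m:=k/d^2$ and $\bar b_l:=\frac1m\sum_{j=0}^{m-1}b_{l-jd}$. Averaging
the last inequality, we get $\|b-\bar b\|_*\le(2/d)^{1/r}+1/k$. On the
other hand, $\bar b$ has at most $2k$ nonzero terms, and
$0\le\bar b_l\le\frac1m\sum_ib_i$ for each of them. Therefore
\[
 \|\bar b\|_*\le(2k)^{1/q}\,\frac{3k^{1-1/r}}{m}\le6d^2k^{1/q-1/r}\le6/d
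\]
by \eqref{e:k}. This proves (b).
\end{proof}

\subsection{Rotating infinitely many blocks}
Consider the set of all $(d,\n^1,\dots,\n^d)$, where $d\in\N$ and
$\n^1<\dots<\n^d$ are increasing $k(d)$-tuples. Equip it with the
ultrafilter given by $\lim_{d,\U}\lim_{\n^1}\cdots\lim_{\n^d}$. Let
$\tilde X$ and $\tilde L$ be the corresponding ultrapowers of $X$ and
$\ell_p$. They are Banach lattices, and $\tilde L$ is an $L_p$-space. The
map $N$ extends to $N\colon\tilde X\to\tilde L$. Finitely many disjoint
elements have disjoint representatives, so \eqref{e:disjoint} holds in
$\tilde X$.

For $j\ge0$ define a contraction $E_j$ on $\tilde X$ by
\[
 E_j[y]:=\Big[\Lim_{\n^{j+1},\dots,\n^d}y\Big].
\]
The values $d\le j$ play no role. The same formula defines a contraction
$O_j$ on $\tilde L$. Clearly $E_iE_j=E_{\min\{i,j\}}$, and likewise for
the $O_j$.

These maps are band projections. Indeed, let $y\ge0$. Then $\Lim y\ge0$.
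Moreover, $(\Lim y-y)^+$ is dominated by $\Lim y$ and tends to zero
coordinatewise in the variables $\n^{j+1},\dots,\n^d$. Since
$p,q<\infty$, it tends to zero in norm. Thus $0\le E_j\le I$, and
similarly $0\le O_j\le I$.

On the compact group $\T^\N$ we use the invariant distance
\[
 \varrho(\varphi,\psi):=
 \Big(\sum_{i\ge1}2^{-ir}\lambda(\varphi_i-\psi_i)^r\Big)^{1/r}.
\]

\begin{proposition}\label{p:torus}
Suppose that $\ell_r$ coarse Lipschitz embeds into $X$. Then there are
$a>0$ and $\Phi\colon\T^\N\to\tilde X$ such that, for all $\varphi,\psi$
and all $i\ge1$:
\begin{enumerate}[(i)]
\item $a\varrho(\varphi,\psi)\le\|\Phi(\varphi)-\Phi(\psi)\|
 \le\varrho(\varphi,\psi)$;
\item $\|\Phi(\varphi)-E_i\Phi(\varphi)\|\le2^{1-i}$;
\item $E_{i-1}\Phi(\varphi)$ does not depend on $\varphi_i$;
\item if $r<q$, then $N\big((E_i-E_{i-1})\Phi(\varphi)\big)$ lies in the
band $(O_i-O_{i-1})\tilde L$.
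\end{enumerate}
\end{proposition}

\begin{proof}
Let $F$ satisfy \eqref{e:CL} and $F(0)=0$. Set $F_d(x):=F(Bkx)/(ABk)$ and
$a:=A^{-2}$. Then
\[
 a\|x-y\|-1/k\le\|F_d(x)-F_d(y)\|\le\|x-y\|+1/k .
\]
Define
\[
 \Phi(\varphi):=\Big[F_d\Big(\sum_{j=1}^d2^{-j}u(\varphi_j;\n^j)\Big)\Big].
\]
The blocks have disjoint supports, which gives (i). If we keep only the
first $i$ blocks, we obtain an element that is fixed by $E_i$ and lies
within $2^{-i}$ of $\Phi(\varphi)$. This gives (ii).

Now fix $d\ge i$, the tuples $\n^1,\dots,\n^{i-1}$, and all phases other
than $\varphi_i$. Lemma~\ref{l:block} applies to
\[
 H(x):=\Lim_{\n^{i+1},\dots,\n^d}
 F_d\Big(2^{-i}x+\sum_{j\ne i}2^{-j}u(\varphi_j;\n^j)\Big).
\]
The vectors $H(u(\varphi_i;\n^i))$ represent $E_i\Phi(\varphi)$, and the
vectors $w(\varphi_i)$ represent $E_{i-1}\Phi(\varphi)$. Hence (iii)
follows from part (a) of the lemma as $d\to\infty$. Finally, the element
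$f:=N((E_i-E_{i-1})\Phi(\varphi))$ satisfies $O_if=f$, and $O_{i-1}f$ is
represented by the vectors $c(\varphi_i)$. If $r<q$, then $O_{i-1}f=0$ by
part (b). This proves (iv).
\end{proof}

\section{Differentiation on the torus}\label{s:diff}

Let $\Phi$ be as in Proposition~\ref{p:torus}. We write $te_i$ for the
element of $\T^\N$ with $t$ in the $i$-th place and zero elsewhere.
Integrals are taken with respect to the Haar probability measure.

\subsection{Localization of partial derivatives}
If $p=1$ or $q=1$, then $\Phi$ need not have partial derivatives, so we
work with their average size. For a band projection $Q$ on $\tilde X$, set
\[
 \nu_i(Q):=\sup_{t>0}\frac1t\int
 \big\|Q\big(\Phi(\varphi+te_i)-\Phi(\varphi)\big)\big\|\,d\varphi .
\]
As a function of $t$, the integral is subadditive and at most $2\pi t$.
Hence the supremum is also the limit as $t\to0^+$.

\begin{lemma}\label{l:tail}
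For every $i$ we have $\nu_i(I-E_j)\to0$ as $j\to\infty$.
\end{lemma}

\begin{proof}
The sequence is nonincreasing. Suppose that it stays above some $\eta>0$.
By Proposition~\ref{p:torus}(ii),
$\nu_i(I-E_j)=\sup_{J>j}\nu_i(E_J-E_j)$. So there are $j_1<j_2<\cdots$
such that the disjoint band projections $Q_l:=E_{j_{l+1}}-E_{j_l}$ satisfy
$\nu_i(Q_l)>\eta$. By \eqref{e:disjoint},
$\sum_{l\le n}\|Q_ly\|\le n^{1-1/\theta}\|y\|$ for all $y\in\tilde X$.
Apply this to the increments of $\Phi$, integrate, divide by $t$, and let
$t\to0^+$. We get $n\eta\le2\pi n^{1-1/\theta}$ for every $n$, which is
absurd.
\end{proof}

\begin{lemma}\label{l:vectors}
There is $C\ge1$ such that for every $M\in\N$ there are disjoint
$z_1,\dots,z_M\in\tilde X$ with
\begin{equation}\label{e:z}
 C^{-1}|S|^{1/r}\le\Big\|\sum_{m\in S}z_m\Big\|\le C|S|^{1/r},
 \qquad S\subseteq\{1,\dots,M\}.
\end{equation}
If $r<q$, then $N(z_1),\dots,N(z_M)$ are disjoint as well.
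\end{lemma}

\begin{proof}
Fix $M$ and $\eps>0$. By Lemma~\ref{l:tail} we can choose
$1\le i_1<\dots<i_{M+1}$ with
$2^{i_m}\nu_{i_m}(I-E_{i_{m+1}-1})\le\eps$ for $m\le M$. Set
\[
 Q_m:=E_{i_{m+1}-1}-E_{i_m-1},\quad t:=2^{-i_M-1},\quad
 v_m:=2^{i_m}t\,e_{i_m},\quad v_S:=\sum_{m\in S}v_m .
\]
By Proposition~\ref{p:torus}(iii), $E_{i_m-1}$ annihilates the increments
of $\Phi$ in the direction $v_m$. Therefore
\[
 \int\big\|(I-Q_m)\big(\Phi(\varphi+v_m)-\Phi(\varphi)\big)\big\|\,d\varphi
 \le\eps t .
\]
Haar measure is invariant, so there is a single $\varphi$ such that
\begin{equation}\label{e:good}
 \big\|(I-Q_m)\big(\Phi(\varphi+v_S+v_m)-\Phi(\varphi+v_S)\big)\big\|
 \le\eps't
\end{equation}
for all $m$ and $S$, where $\eps':=M2^M\eps$. Define
\[
 \Delta_S:=t^{-1}\big(\Phi(\varphi+v_S)-\Phi(\varphi)\big),\qquad
 z_m:=Q_m\Delta_{\{m\}} .
\]
The $z_m$ are disjoint. Since $\lambda(s)$ is comparable to $|s|$,
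Proposition~\ref{p:torus}(i) shows that $\|\Delta_S\|$ is comparable to
$|S|^{1/r}$, with constants that depend only on $a$ and $r$.

Let $m\in S$. Write $\Delta_S-\Delta_{\{m\}}$ as a telescoping sum of
increments in the directions $v_l$, $l\in S\setminus\{m\}$. Since
$Q_m=Q_m(I-Q_l)$, inequality \eqref{e:good} gives
$\|Q_m\Delta_S-z_m\|\le M\eps'$. Telescoping $\Delta_S$ itself gives in
the same way $\|(I-\sum_{m\in S}Q_m)\Delta_S\|\le M\eps'$. Thus
\[
 \Big\|\Delta_S-\sum_{m\in S}z_m\Big\|\le M(M+1)\eps',
\]
and \eqref{e:z} follows if $\eps$ is small enough.

If $r<q$, then Proposition~\ref{p:torus}(iv) and the subadditivity of $N$
show that $N(z_m)\in(O_{i_{m+1}-1}-O_{i_m-1})\tilde L$. These bands are
disjoint.
\end{proof}

\subsection{Proof of Theorem~\ref{t:embed}}
The spaces $\ell_p$ and $\ell_q$ are subspaces of $X$. Conversely, suppose
that $\ell_r$ coarse Lipschitz embeds into $X$ and that $r\ne q$. Take
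$z_1,\dots,z_M$ from Lemma~\ref{l:vectors}.

If $r<q$, then $\|\sum z_m\|^p=\sum\|z_m\|^p$. By \eqref{e:z}, $M^{1/r}$
is comparable to $M^{1/p}$ for all $M$. Hence $r=p$.

Let $r>q$. By \eqref{e:disjoint} and \eqref{e:z} we have
$r\le\max\{p,q\}$, and so $q<r\le p$. Put $\sigma:=p/q>1$ and
$f_m:=N(z_m)^q$. These are nonnegative functions in an $L_\sigma$-space,
and $\|\sum_Sf_m\|_\sigma^\sigma=\|\sum_Sz_m\|^p$. Rosenthal's inequality
\cite{Ros70} says that independent nonnegative random variables satisfy
\[
 \E\Big(\sum\xi_j\Big)^\sigma\le
 K_\sigma\Big(\sum\E\xi_j^\sigma+\Big(\sum\E\xi_j\Big)^\sigma\Big).
\]
Let $m_1,\dots,m_n$ be independent and uniform in $\{1,\dots,M\}$. Apply
the inequality pointwise to $\xi_j=f_{m_j}$ and integrate. By \eqref{e:z},
\[
 \E\Big\|\sum_{j=1}^nf_{m_j}\Big\|_\sigma^\sigma
 \le K_\sigma C^p\big(n+n^\sigma M^{p/r-p/q}\big).
\]
Fix $n$ and let $M\to\infty$. With probability tending to one the $m_j$
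are distinct, and then $\|\sum_jf_{m_j}\|_\sigma^\sigma\ge C^{-p}n^{p/r}$.
Hence $n^{p/r}\le K_\sigma C^{2p}n$ for every $n$. This gives $r\ge p$,
and so $r=p$. \qed

\section{Complemented subspaces of $L_p(L_q)$}\label{s:linear}

\subsection{Notation}
In this section $1<p,q<\infty$, and $Z=L_p(L_q)$ is regarded as a space of
functions on $[0,1]^2$. Its dual is $L_{p'}(L_{q'})$, and each definition
for $Z$ applies to $Z^*$ with the conjugate exponents. We fix a bounded
projection $P$ on $Z$. Set $N(z)(s):=\|z(s,\cdot)\|_q$. For
$A\subseteq[0,1]$, let $1_Az$ be the restriction of $z$ to
$A\times[0,1]$, and put
\[
 [z]_\delta:=\sup\{\|1_Az\|:|A|\le\delta\}.
\]
The product Haar system is an unconditional basis of $Z$, see
\cite{Cap82}. We enumerate it and denote its partial sum projections by
$S_m$. The letters $\epsilon_i$ stand for independent random signs.
Standard facts of the linear theory can be found in \cite{AK16}.

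\begin{definition}[Concentrated subspace]
A subspace $Y\subseteq Z$ is \emph{concentrated} if there are $c>0$ and a
function $w$ on $[0,1]^2$ such that
\[
 \limsup_n\big([y_n]_\delta+\|wy_n\|_{L_2}\big)>c
\]
for every normalized weakly null sequence $(y_n)$ in $Y$ and every
$\delta>0$. Here we require that $w=0$ if $p\ne2$, and that
$\|wz\|_{L_2}\le\|z\|$ for all $z\in Z$ if $p=2$.
\end{definition}

\subsection{Factorization through $\Bpq$}
The next lemma uses the blocking method of \cite{JO74}.

\begin{lemma}\label{l:factor}
Suppose that $PZ$ is concentrated, or that $p=2\ge q$. Suppose also that
$P^*Z^*$ is concentrated, or that $p'=2\ge q'$. Then $PZ$ is isomorphic to
a complemented subspace of $\Bpq$.
\end{lemma}

\begin{proof}
For $0=m_0<m_1<\cdots$ put $D_n:=S_{m_n}-S_{m_{n-1}}$. We claim that, if
each $m_n$ is large enough in terms of the preceding ones, then
\begin{equation}\label{e:PD}
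 \Big(\sum_n\|PD_nz\|^p\Big)^{1/p}\le C\|z\|,\qquad z\in Z.
\end{equation}
Let $\|z\|=1$ and $y_n:=PD_nz$. By unconditionality, all finite sums
$\sum\pm y_n$ are bounded by a constant $K$ that is independent of $z$. If
$p=2\ge q$, then $Z$ has cotype $2$ and the claim follows.

Suppose that $PZ$ is concentrated. For all $\delta,\eta>0$ there is $m$
such that
\begin{equation}\label{e:far}
 c\|Px\|\le[Px]_\delta+\|wPx\|_{L_2}+\eta\|x\|
 \qquad\text{whenever }S_mx=0 .
\end{equation}
Indeed, normalized counterexamples $x_m$ would be weakly null and satisfy
$\|Px_m\|\ge\eta/c$. The sequence $Px_m/\|Px_m\|$ would then contradict
the definition.

Let $n\ge2$. Given $m_0,\dots,m_{n-2}$, choose $\delta_n>0$ so that
$[PD_lx]_{\delta_n}\le2^{-n}\|x\|$ for all $l\le n-2$ and $x\in Z$. This
is possible because the $PD_l$ have finite rank. Then take $m_{n-1}$ so
large that \eqref{e:far} holds with $m=m_{n-1}$, $\delta=\delta_n$ and
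$\eta=2^{-n}$.

Pick $A_n$ with $|A_n|\le\delta_n$ and
$\|1_{A_n}y_n\|\ge[y_n]_{\delta_n}-2^{-n}$. Let
$A_n':=A_n\setminus\bigcup_{l\ge n+2}A_l$. Then
\[
 c\|y_n\|\le\|1_{A_n'}y_n\|+\|wy_n\|_{L_2}+C2^{-n}.
\]
For $n$ of a fixed parity the sets $A_n'$ are disjoint. Jensen's
inequality on each of them gives
$\sum\|1_{A_n'}y_n\|^p\le\E\|\sum\epsilon_ny_n\|^p\le K^p$, where the sums
are over that parity. If $p=2$, then also
$\sum\|wy_n\|_{L_2}^2=\E\|w\sum\epsilon_ny_n\|_{L_2}^2\le K^2$. This proves
\eqref{e:PD}.

The same argument applies to $P^*$ and the $D_n^*$. Choose $(m_n)$ so that
both estimates hold and, in addition,
\[
 \|(I-S_{m_{n+1}})PS_{m_n}\|+\|S_{m_n}P(I-S_{m_{n+1}})\|\le2^{-n}.
\]
This is possible since the basis is shrinking. Then $D_nP$ differs from
$D_nP(D_{n-1}+D_n+D_{n+1})$ by $O(2^{-n})$ in norm, and likewise for
$D_n^*P^*$. Hence
\[
 \Big(\sum\|D_nPz\|^p\Big)^{1/p}\le C\|z\|,\qquad
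 \Big(\sum\|D_n^*P^*z^*\|^{p'}\Big)^{1/p'}\le C\|z^*\| .
\]
Let $V:=(\sum D_nZ)_{\ell_p}$. By the first inequality,
$y\mapsto(D_ny)_n$ is bounded from $PZ$ to $V$. By the second,
$(z_n)_n\mapsto\sum Pz_n$ is bounded from $V$ to $PZ$. The composition is
the identity of $PZ$. Finally, the spaces $D_nZ$ are uniformly
complemented in spaces of dyadic step functions, which are isometric to
spaces $\ell_p^j(\ell_q^j)$. So $V$ is isomorphic to a complemented
subspace of $\Bpq$.
\end{proof}

\subsection{Three kinds of sequences: Proof of Proposition~\ref{p:JO}}
Assume that $p\notin\{2,q\}$ and that $PZ$ contains neither $\ell_2$ nor
$\ell_q$. We call a bounded sequence $(u_n)$ in $Z$
\begin{itemize}
\item \emph{outer}, with exponent $p$, if $u_n=1_{A_n}u_n$ with
$|A_n|\to0$;
\item \emph{inner}, with exponent $q$, if $\sup_n\|N(u_n)\|_\infty<\infty$
and $|\operatorname{supp}u_n|\to0$;
\item \emph{flat}, with exponent $2$, if it is weakly null and
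$\sup_n\|u_n\|_\infty<\infty$.
\end{itemize}
Outer and inner sequences tend to zero in $L_1([0,1]^2)$, and hence weakly
in $Z$.

A sequence with exponent $a$ has a subsequence that is dominated by the
unit vector basis of $\ell_a$. In the first two cases, pass to a
subsequence and make a summable perturbation so that the sets $A_n$,
respectively the supports, become disjoint. In the third case, use the
upper $\ell_2$-estimate for a subsequence of a weakly null sequence in
$L_{\max\{p,q,2\}}([0,1]^2)$.

\begin{lemma}\label{l:pitt}
Let $(u_n)$ in $Z$ have exponent $a$, and let $(v_n)$ in $Z^*$ have
exponent $b'$. If $b<a$, or if $b=a\ne p$, then
$\langle Pu_n,v_n\rangle\to0$.
\end{lemma}

\begin{proof}
Otherwise a subsequence gives bounded operators $U\colon\ell_a\to Z$ and
$V\colon Z\to\ell_b$ such that the diagonal of $VPU$ is bounded away from
zero. So $VPU$ is not compact. For $b<a$ this contradicts Pitt's theorem.
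For $b=a$ the operator $VPU$ fixes a copy of $\ell_a$, so $PZ$ contains
$\ell_a$. This is impossible, since $a\in\{2,q\}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:JO}]
We show that $PZ$ is concentrated, using only the conclusion of
Lemma~\ref{l:pitt}. That conclusion is unchanged when $(Z,P)$ is replaced
by $(Z^*,P^*)$. Hence $P^*Z^*$ is concentrated as well, and
Lemma~\ref{l:factor} finishes the proof.

Let $(y_n)$ be normalized and weakly null in $PZ$, and let $\eps>0$. We
pass to subsequences freely. Recall the splitting lemma: a bounded
sequence in $L_1$ has a subsequence that becomes uniformly integrable
after sets of measure tending to zero are removed.

Apply it to $N(y_n)^p$. We get sets $A_n$ with $|A_n|\to0$ and a number
$K$ such that the restriction of $y_n$ to $\{N(y_n)>K\}\setminus A_n$ has
norm at most $\eps$. The sequence $y_n^o:=1_{A_n}y_n$ is outer.

Let $y_n'$ be the restriction of $y_n$ to $\{N(y_n)\le K\}\setminus A_n$,
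and apply the splitting lemma to $|y_n'|^q$ on $[0,1]^2$. This splits
$y_n'$ into three disjoint parts: an inner sequence $y_n^i$, a uniformly
bounded sequence, and a remainder that is as small as we like in
$L_q([0,1]^2)$. Since $N(y_n')\le K$, we can make the remainder have norm
at most $\eps$ in $Z$. The weak limit of the uniformly bounded part then
has norm at most $2\eps$. Subtracting it gives a flat sequence $y_n^f$
with
\begin{equation}\label{e:split}
 \|y_n-y_n^o-y_n^i-y_n^f\|\le4\eps .
\end{equation}
For $\tau\in\{o,i,f\}$, let $e(\tau)$ be the exponent of $(y_n^\tau)$ and
let $\alpha^\tau:=\lim\|y_n^\tau\|$.

Let $\tau\in\{i,f\}$ and suppose that $\alpha^\tau>\eps$. Let $u_n$ be the
restriction of $y_n^\tau$ to $\{N(y_n^\tau)\ge\eps\}$, so that
$\|u_n\|\ge\|y_n^\tau\|-\eps$. Its norming functional is
\[
 v_n=\|u_n\|^{1-p}N(u_n)^{p-q}|u_n|^{q-1}\operatorname{sign}u_n .
\]
If $\tau=i$, then $(v_n)$ is inner in $Z^*$. If $\tau=f$, then $(v_n)$ is
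uniformly bounded, and we make it flat by subtracting its weak limit. In
both cases $\|v_n\|\le2$ and
$\liminf\langle y_n^\tau,v_n\rangle\ge\alpha^\tau-\eps$.

Moreover, $\langle y_n^\sigma,v_n\rangle\to0$ for $\sigma\ne\tau$. Indeed,
either the two factors are disjoint, or one of them is uniformly bounded
and the other tends to zero in $L_1$. Now insert \eqref{e:split} into both
sides of $\langle y_n,v_n\rangle=\langle Py_n,v_n\rangle$. Since
$e(\tau)\ne p$, Lemma~\ref{l:pitt} gives
\[
 \alpha^\tau\le2\|P\|\sum_{\sigma:\,e(\sigma)<e(\tau)}\alpha^\sigma
 +(9+8\|P\|)\eps .
\]
This inequality is trivial if $\alpha^\tau\le\eps$. Use it for $\tau=i$
and $\tau=f$ in increasing order of the exponents. We get
$\alpha^i+\alpha^f\le C(\alpha^o+\eps)$, where $C$ depends only on
$\|P\|$. Since $1\le\alpha^o+\alpha^i+\alpha^f+4\eps$, a small choice of
$\eps$ gives $\alpha^o>c:=1/(2C+2)$. Hence $\limsup_n[y_n]_\delta>c$ for
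every $\delta>0$.
\end{proof}

\subsection{A change of density for $p=2$}

\begin{lemma}\label{l:density}
Let $p=2<q$ and let $Y$ be a subspace of $Z$. Suppose that there is
$c_0>0$ such that
\begin{equation}\label{e:lower}
 \lim_{\n}\E\Big\|\sum_{i=1}^k\epsilon_iy^i_{n_i}\Big\|^2\ge c_0k
\end{equation}
for all $k$ and all normalized weakly null sequences
$(y_n^1)_n,\dots,(y_n^k)_n$ in $Y$. Then $Y$ is concentrated.
\end{lemma}

\begin{proof}
Let $W:=L_1(L_{q/2})$, so that $\|z^2\|_W=\|z\|^2$. By Khintchine's
inequality, \eqref{e:lower} gives a constant $c_1>0$ with
\begin{equation}\label{e:squares}
 \lim_{\n}\Big\|\sum_{i=1}^k(y^i_{n_i})^2\Big\|_W\ge2c_1k .
\end{equation}
Let $\mathcal S$ be the set of normalized weakly null sequences $y=(y_n)$
in $Y$ such that $\lim_\U[y_n]_\delta^2\le c_1$ for some $\delta>0$. For
each $y\in\mathcal S$ fix such a $\delta$, and let $f_n$ be the
restriction of $y_n^2$ to $\{N(y_n)^2\le1/\delta\}$. By Chebyshev's
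inequality, $\lim_\U\|y_n^2-f_n\|_W\le c_1$. The sequence $(f_n)$ is
bounded in $L_{q/2}([0,1]^2)$. Let $\sigma_y\ge0$ be its weak limit along
$\U$.

Take $y^1,\dots,y^k\in\mathcal S$ and apply \eqref{e:squares} with each of
them repeated $m$ times. The space $L_{q/2}$ is uniformly smooth of power
type $t:=\min\{q/2,2\}>1$. So the norm of the sum of the $km$ weakly null
terms $f_n-\sigma_y$ has iterated limit $O(m^{1/t})$ in $L_{q/2}$, and
hence in $W$. Dividing by $km$ and letting $m\to\infty$, we obtain
\[
 \Big\|\frac1k\sum_{i=1}^k\sigma_{y^i}\Big\|_W\ge c_1 .
\]
Thus the convex hull of $\{\sigma_y:y\in\mathcal S\}$ has distance at
least $c_1$ from the origin. By the Hahn--Banach theorem there is $h$ in
the unit ball of $W^*=L_\infty(L_{(q/2)'})$ with
$\langle\sigma_y,h\rangle\ge c_1$ for all $y\in\mathcal S$.

Set $w:=|h|^{1/2}$. Then $\|wz\|_{L_2}\le\|z\|$ for all $z\in Z$, and
$\lim_\U\|wy_n\|_{L_2}^2\ge c_1$ for all $y\in\mathcal S$. Every other
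normalized weakly null sequence in $Y$ has $\lim_\U[y_n]_\delta^2>c_1$ for
all $\delta>0$. So $Y$ is concentrated.
\end{proof}

\section{Rigidity of Besov spaces on the torus}\label{s:rigid}

We need two known results.

\begin{theorem}[\cite{HM82}, see also {\cite[Chapter~7]{BL00}}]\label{t:HM}
Let $Y$ be a separable Banach space with a bi-Lipschitz embedding into a
reflexive space $V$. Then $Y$ is isomorphic to a subspace of $V$. If the
image of the embedding is a Lipschitz retract of $V$, then $Y$ is
isomorphic to a complemented subspace of $V$.
\end{theorem}

\begin{theorem}[Levy--Raynaud, see \cite{HLR91}]\label{t:LR}
Every ultrapower of $L_p(L_q)$, $1\le p,q<\infty$, is isometric to a band
in a space $L_p(\mu;L_q(\nu))$.
\end{theorem}

A separable subspace of $L_p(\mu;L_q(\nu))$ lies in a separable space of
the same form, which is isometric to a complemented subspace of
$L_p(L_q)$. Hence a separable subspace of an ultrapower of $\Bpq$ or of
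$\ell_p(\ell_q)$ embeds into $L_p(L_q)$. If it is complemented in the
ultrapower, then it embeds as a complemented subspace.

\begin{proof}[Proof of Theorem~\ref{t:rigid}]
For $q=p$ this is the theorem of \cite{JLS96}; see \cite{GLZ14} for its
coarse version. So let $q\ne p$, put $X:=\Bpq$, and let $F\colon Y\to X$
be a coarse equivalence. Then $Y$ is separable, and
$[y_n]\mapsto[F(ny_n)/n]$ is a bi-Lipschitz bijection from $Y_\U$ onto the
superreflexive space $X_\U$. By Theorem~\ref{t:HM}, $Y$ is superreflexive.
Both $X$ and $Y$ are therefore complemented in their ultrapowers. By
Theorem~\ref{t:HM} again, $Y$ embeds complementably into $X_\U$, and $X$
embeds complementably into $Y_\U$. In particular, we may assume that
$Y=PZ$ for a projection $P$ on $Z=L_p(L_q)$.

\emph{Step 1: $Y$ embeds complementably into $X$.} By Lemma~\ref{l:app},
$Y$ contains no $\ell_s$ with $1<s<\infty$ and $s\ne p$. If $p\ne2$, then
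Proposition~\ref{p:JO} applies. If $p=2<q$, then Lemma~\ref{l:app}(b)
gives \eqref{e:lower}, and we apply Lemmas~\ref{l:density}
and~\ref{l:factor}.

Let $p=2>q$. We check \eqref{e:lower} for $P^*Z^*$, after which the same
two lemmas apply. Let $(v_n^i)_n$, $i\le k$, be normalized weakly null
sequences in $P^*Z^*$. Let $z_n^i\in Z$ be a unit vector that norms
$v_n^i$, and let $z^i$ be the weak limit of $(z_n^i)_n$ along $\U$. The
vectors $y_n^i:=P(z_n^i-z^i)$ have norm at most $2\|P\|$, are weakly null
along $\U$, and satisfy $\langle y_n^i,v_n^i\rangle\to1$. By
Lemma~\ref{l:app}(a),
\[
 k=\lim_{\n}\E\Big\langle\sum\epsilon_iy^i_{n_i},
 \sum\epsilon_iv^i_{n_i}\Big\rangle
 \le C\sqrt k\,\lim_{\n}
 \Big(\E\Big\|\sum\epsilon_iv^i_{n_i}\Big\|^2\Big)^{1/2},
\]
as required.

\emph{Step 2: $X$ embeds complementably into $Y$.} We now regard $Y$ as a
complemented subspace of $X$. The spaces $\ell_q^M$ are uniformly
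complemented in $Y_\U$, and hence in $Y$, because $(Y_\U)^*=(Y^*)_\U$. So
for every $M$ there are $U\colon\ell_q^M\to Y$ and $V\colon X\to\ell_q^M$
with $VU=I$ and with norms bounded independently of $M$.

Let $\Pi_m$ be the projection of $X$ onto its first $m$ summands. Fix
$n,m\in\N$ and $\eps>0$. If $M$ is large, then by compactness there are
$2n$ indices $i$ for which the vectors $\Pi_mUe_i$ lie within $\eps/n$ of
each other, and so do the functionals $\Pi_m^*V^*e_i^*$. Group these
indices in pairs and take differences. This yields uniformly bounded
operators $U_n\colon\ell_q^n\to Y$ and $V_n\colon X\to\ell_q^n$ with
\[
 V_nU_n=I,\qquad\|\Pi_mU_n\|\le\eps,\qquad\|V_n\Pi_m\|\le\eps .
\]
For large $m'$, the operators $(I-\Pi_{m'})U_n$ and $V_n(I-\Pi_{m'})$ have
norm at most $\eps$ too. By induction we obtain projections $Q_n$ onto
disjoint intervals of summands such that
$\sum_n(\|U_n-Q_nU_n\|+\|V_n-V_nQ_n\|)$ is as small as we like. Then
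$(x_n)\mapsto\sum U_nx_n$ is bounded from $X$ to $Y$, and
$y\mapsto(V_ny)_n$ is bounded from $Y$ to $X$. Their composition is close
to the identity of $X$, hence invertible. This proves Step~2.

The spaces $X$ and $\ell_p(X)$ embed complementably into each other. By
the two steps, so do $Y$ and $\ell_p(X)$. Pe{\l}czy\'nski's decomposition
method shows that both $X$ and $Y$ are isomorphic to $\ell_p(X)$.
\end{proof}

\section{Examples}\label{s:ex}

Theorem~\ref{t:embed} separates several classical spaces that are finitely
representable in each other.

\begin{corollary}
Let $1\le p,q<\infty$.
\begin{enumerate}[(a)]
\item If $p<2$, then $L_p$ does not coarse Lipschitz embed into
$\ell_p(\ell_2)$.
\item If $2\notin\{p,q\}$, then none of $\ell_p(L_q)$, $L_p(\ell_q)$ and
$L_p(L_q)$ coarse Lipschitz embeds into $\ell_p(\ell_q)$.
\end{enumerate}
In particular, none of these pairs of spaces is uniformly homeomorphic.
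\end{corollary}

\begin{proof}
The space $L_p$ contains $\ell_r$ for $p<r<2$, and the three spaces in (b)
contain $\ell_2$.
\end{proof}

The theorem also restricts arbitrary domains.

\begin{corollary}
Let $1<p,q<\infty$. Every infinite-dimensional Banach space that coarse
Lipschitz embeds into $\ell_p(\ell_q)$ contains an isomorphic copy of
$\ell_p$ or of $\ell_q$.
\end{corollary}

\begin{proof}
We may assume that the space is separable. It has a bi-Lipschitz embedding
into an ultrapower of $\ell_p(\ell_q)$. By Theorems~\ref{t:HM}
and~\ref{t:LR}, it embeds linearly into $L_p(L_q)$. Krivine and Maurey
\cite{KM81} proved that $L_p(L_q)$ is stable, and that every
infinite-dimensional closed subspace of a stable space contains some
$\ell_r$ with $1\le r<\infty$. By Theorem~\ref{t:embed}, $r\in\{p,q\}$.
\end{proof}

\appendix
\section{Two asymptotic estimates}\label{s:app}

Part (a) below is the argument of Kalton and Randrianarivony \cite{KR08}.
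Part (b) is a form of the iterated midpoint argument of Kalton
\cite{Kal13}. We include the proofs because we need several sequences at
once.

\begin{lemma}\label{l:app}
Let $1<p<\infty$, let $X$ be an $\ell_p$-sum of finite-dimensional spaces,
and let $F\colon Y\to X$ satisfy \eqref{e:CL}. Let
$(y_n^1)_n,\dots,(y_n^k)_n$ be weakly null along $\U$.
\begin{enumerate}[(a)]
\item If all $\|y_n^i\|\le1$, then
$\lim_{\n}\|\sum_iy^i_{n_i}\|\le4A^2k^{1/p}$.
\item If all $\|y_n^i\|=1$, then
$\lim_{\n}\E\|\sum_i\epsilon_iy^i_{n_i}\|^p\ge(4A^2)^{-p}k$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $(h_n)$ is bounded and weakly null in $X$ along $\U$, then
\begin{equation}\label{e:asy}
 \lim\|x+h_n\|^p=\|x\|^p+\lim\|h_n\|^p,\qquad x\in X .
\end{equation}

(a) For $R>0$ let $G(\n):=F(R\sum_iy^i_{n_i})$, and let $G_l$ be its weak
limit over the last $k-l$ variables. Then $\|G_l-G_{l-1}\|\le2AR+B$. By
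\eqref{e:asy}, $\lim_{\n}\|G(\n)-G_0\|\le k^{1/p}(2AR+B)$. Since the norm
of $Y$ is weakly lower semicontinuous,
\[
 \frac RA\lim_{\n}\Big\|\sum_iy^i_{n_i}\Big\|-B
 \le\lim_{\n}\lim_{\bar m}\|G(\n)-G(\bar m)\|\le2k^{1/p}(2AR+B).
\]
Divide by $R$ and let $R\to\infty$.

(b) Set $\omega(v):=\sup_x\|F(x+v)-F(x)\|$. Let $(y_n)$ be one of the
sequences, let $x,v\in Y$, and let $R\ge2AB$. Write $F(x+Ry_n)=z+h_n$ with
$(h_n)$ weakly null. Since $\lim_n\lim_m\|y_n-y_m\|\ge1$, we have
$\lim\|h_n\|\ge R/(4A)$. Also
$\omega(v\pm Ry_n)\ge\|z+h_n-F(x\mp v)\|$. By \eqref{e:asy} and convexity,
and after taking the supremum over $x$, we get
\[
 \lim_n\frac{\omega(v+Ry_n)^p+\omega(v-Ry_n)^p}{2}
 \ge\Big(\frac{\omega(2v)}2\Big)^p+\Big(\frac R{4A}\Big)^p .
\]
Put $R_j:=2^{k-j}R$ and
$a_j:=R_j^{-p}\lim_{\n}\E\,\omega(R_j\sum_{i\le j}\epsilon_iy^i_{n_i})^p$.
The last inequality gives $a_j\ge a_{j-1}+(4A)^{-p}$, so
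$a_k\ge(4A)^{-p}k$. Now use $\omega(v)\le A\|v\|+B$ and let $R\to\infty$.
\end{proof}

\end{document}
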